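\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\FC{\operatorname{FC}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title[Reduced $C^*$-Algebras and $\ell^p$-Cohomology]{On the Structure of Reduced $C^*$-Algebras of Groups with Non-trivial $\ell^p$-Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable group with no non-trivial finite normal subgroup. We prove that $C^*_r(G)$ is selfless if the first $\ell^2$-Betti number of $G$ is positive. Hence it has strict comparison and stable rank one, and the positive cone of its $K_0$ group is determined by the trace. The same holds if $G$ is non-amenable and has an unbounded quasi-cocycle into some $\ell^p(G)$, or if $G$ is finitely generated and has non-zero reduced $\ell^p$-cohomology in degree one. We deduce that the latter cohomology vanishes for all finitely generated amenable groups and all $1<p<\infty$. This is the degree one case of a conjecture of Gromov.
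\end{abstract}

\maketitle

\section{Introduction}

Powers' theorem \cite{P75} on the simplicity of $C^*_r(\mathbb{F}_2)$ was extended to free products by Paschke and Salinas \cite{PS79} and by Avitzour \cite{A82}. Under Avitzour's condition, Dykema and R\o rdam \cite{DR98} compared projections by means of the trace, and Ivanov \cite{I11} carried both results over to amalgamated free products. These properties are now known to follow from a single one, the selflessness of Robert \cite{R25}, which also implies strict comparison and stable rank one. Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKP25} established it for acylindrically hyperbolic groups with rapid decay and no non-trivial finite normal subgroup. Ozawa \cite{O25} removed the rapid decay assumption and treated groups with a topologically free extreme boundary. Linear groups, further groups of homeomorphisms and a family of amalgams are treated in \cite{V26}, \cite{Ar26} and \cite{GKPT26}. Whether every $C^*$-simple group has a selfless reduced $C^*$-algebra is an open problem \cite[Problem XCI]{STW25}.

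Apart from geometry and linearity, a main source of $C^*$-simple groups is cohomology. Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO17} showed that a group with positive first $\ell^2$-Betti number and no non-trivial finite normal subgroup is $C^*$-simple. Such a group can be a torsion group \cite{LO11} or a finitely generated simple group \cite{OT13}, and then it is neither acylindrically hyperbolic nor linear. To our knowledge, neither strict comparison nor stable rank one was known for this class.

We prove selflessness for all these groups (Theorem \ref{thm:main} and Corollary \ref{cor:betti}). More generally, we prove it for every countable group $G$ with no non-trivial finite normal subgroup that either is non-amenable and has an unbounded quasi-cocycle into some $\ell^p(G)$, or is finitely generated and has non-zero reduced $\ell^p$-cohomology in degree one. In fact we find retractions $G*\mathbb{Z}\to G$ along which all reduced norms converge. The first alternative includes Thom's class $\mathcal{D}_{reg}$ \cite{T09}, and with it the acylindrically hyperbolic groups. The second is a quasi-isometry invariant. The problem for arbitrary $C^*$-simple groups is not settled here.

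Non-amenability is not assumed in the second alternative; it comes out of the proof. Gromov \cite[\S 8]{G93} conjectured that the reduced $\ell^p$-cohomology of an amenable group vanishes. For $p=2$ this is due to Cheeger and Gromov \cite{CG86}. In degree one it was proved by Tessera \cite{Te09} for a class containing the polycyclic groups, and by Gournay \cite{Go15} for $p\le 2$ and for Liouville groups. We obtain it in degree one for all finitely generated amenable groups and all $1<p<\infty$ (Theorem \ref{thm:gromov}). We are not aware of an earlier proof.

The argument has three steps. In Section \ref{S:3} a random walk yields an element $w$ and a quasi-cocycle which is small on a given finite set and close to $\delta_e$ at $w$. The idea of looking for such a cocycle comes from the proof of the isomorphism of the free group factors \cite{OAI26}, where it is constructed for free groups. The passage from $\ell^p$-cohomology to harmonic functions is Gournay's. In Section \ref{S:4} we show that the $w$-edges of the Cayley graph can then be oriented as in a tree, outside a set of small measure. This uses a directed version of the sublinear expanders of Koml\'os and Szemer\'edi \cite{KS96}. In Section \ref{S:5} the orientations are turned into norm estimates by a theorem of Ozawa.

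\section{Quasi-Cocycles and Preliminaries} \label{S:2}

All groups are countable and discrete, and $e$ is the identity. We use real spaces $\ell^p(G)$, with the action $(g\zeta)(x)=\zeta(g^{-1}x)$, and we write $p'$ for the exponent conjugate to $p$. A map $b:G\to\ell^p(G)$ is a \emph{quasi-cocycle} of defect at most $D$ if
$$\|b(gh)-b(g)-g\,b(h)\|_p\le D\qquad (g,h\in G).$$
When norms are understood, $O(D)$ denotes a vector of norm at most $D$.

Let $G$ be generated by a finite set $S$. For $f:G\to\mathbb{R}$ put $\nabla_sf(x)=f(xs)-f(x)$. Let $D_p(G)$ be the space of functions for which the seminorm $\sum_{s\in S}\|\nabla_sf\|_p$ is finite. The \emph{reduced $\ell^p$-cohomology in degree one}, $\overline{H}^1_p(G)$, is the quotient of $D_p(G)$ by the closure of the finitely supported functions. This closure contains the constants and $\ell^p(G)$.

We will consider groups satisfying one of the following conditions.
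\begin{itemize}
\item[(A)] $G$ is non-amenable and has an unbounded quasi-cocycle into $\ell^p(G)$ for some $1<p<\infty$.
\item[(B)] $G$ is finitely generated and $\overline{H}^1_p(G)\neq 0$ for some $1<p<\infty$.
\end{itemize}
If $\beta_1^{(2)}(G)>0$, then $G$ is non-amenable \cite{CG86} and has an unbounded cocycle into $\ell^2(G)$ \cite[\S 2]{PT11}, so (A) holds. Acylindrically hyperbolic groups satisfy (A) by \cite{H08} and \cite{HO13}.

We write $\FC(G)$ for the normal subgroup of elements with finite conjugacy class. We will use three classical facts.
\begin{itemize}
\item (Young) If $1+1/q=1/p+1/t$, the operator $\zeta\mapsto\sum_y\eta(y)\zeta(\,\cdot\,y)$ maps $\ell^p(G)$ to $\ell^q(G)$ with norm at most $\|\eta\|_t$.
\item (Burkholder \cite{B73}) For $2\le q<\infty$, real martingale differences $d_j$ satisfy $\E|\sum_j d_j|^q\le C_q\,\E(\sum_j d_j^2)^{q/2}$.
\item (Gromov, Varopoulos; see \cite{VSC92}) Suppose $G$ is finitely generated and not virtually nilpotent, and $\mu$ is uniform on a finite symmetric generating set containing $e$. Then $\|\mu^{*k}\|_\infty$ decays faster than any power of $k$.
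\end{itemize}

The next observation is standard. We include its short proof.

\begin{lemma} \label{lemma:fc}
If $G$ satisfies {\rm (B)}, then $N=\FC(G)$ is finite, $G/N$ satisfies {\rm (B)}, and $\FC(G/N)$ is trivial.
\end{lemma}

\begin{proof}
Let $f$ represent a non-zero class. If $z\in N$ has conjugacy class $K$, then
$$|f(zx)-f(x)|\le\sum_{z'\in K}|f(xz')-f(x)|,$$
so $f(z\,\cdot\,)-f\in\ell^p(G)$. Hence $f_n=\frac1n\sum_{i=1}^nf(z_i\,\cdot\,)$ represents the same class for any $z_1,\dots,z_n\in N$.

If $N$ were infinite, we could choose the $z_i$ so that the translates of each $\nabla_sf$ have almost disjoint supports, giving $\|\nabla_sf_n\|_p\le 2n^{1/p-1}\|\nabla_sf\|_p$. The class would then be zero. So $N$ is finite, and the average of $f$ over $N$ gives a non-zero class for $G/N$. Finally, if $gN$ has finite conjugacy class, then so does $g$.
\end{proof}

\section{Random Walks and Isolated Elements} \label{S:3}

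Let $F\subset G$ be finite, $\epsilon>0$ and $q<\infty$. We call $w\in G$ \emph{$(F,\epsilon,q)$-isolated} if there is a quasi-cocycle $\beta:G\to\ell^q(G)$ of defect at most $\epsilon$ with
\begin{equation} \label{equ:1}
\|\beta(w)-\delta_e\|_q\le\epsilon,\qquad \|\beta(s)\|_q\le\epsilon\quad(s\in F).
\end{equation}

Given a probability measure $\mu$ on $G$, let $s_1,s_2,\dots$ be independent with law $\mu$. Put $X_0=e$ and $X_k=s_1\cdots s_k$. The following lemma is all that we will use of (A) and (B) in constructing isolated elements.

\begin{lemma} \label{lemma:data}
Suppose that $G$ satisfies {\rm (A)} or {\rm (B)}. Then there are an exponent $2\le p<\infty$, a quasi-cocycle $b:G\to\ell^p(G)$, a symmetric probability measure $\mu$ whose support generates $G$, a bounded function $a:G\to\mathbb{R}$ and $c>0$ such that:
\begin{enumerate}
\item[(i)] $\sum_k\mu^{*k}(e)<\infty$ and $\E\|b(s_1)\|_p^p<\infty$;
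\item[(ii)] the vectors $m_k=\E\, b(X_k)$ are bounded in $\ell^p(G)$;
\item[(iii)] $\E\, a(s_1)=0$, and $\E\big[a(s_j)\,b(X_k)(X_{j-1})\big]\ge c$ for $1\le j\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that (A) holds, with a quasi-cocycle $b$ of defect $D$ into $\ell^p(G)$. Choose a symmetric $\mu_0$ of full support with $\sum_s\mu_0(s)\|b(s)\|_p^{p+2}<\infty$. By Kesten's theorem and interpolation, left convolution by $\mu_0$ has norm $\rho<1$ on $\ell^p(G)$. For $g\ne e$ put
$$\mu=(1-t)\mu_0+\tfrac t3(\delta_g+\delta_{g^{-1}}+\delta_e),$$
where $0<t\le\frac12$ is so small that $t(\|b(g)\|_p+\|b(g^{-1})\|_p+\|b(e)\|_p)\le1$. Convolution by $\mu$ has norm at most $(1+\rho)/2$, and
$$m_{k+1}=m_1+\mu*m_k+O(D),\qquad \|m_0\|_p\le D.$$
Hence $\sup_k\|m_k\|_p\le M$ for a constant $M$ that does not depend on $g$.

Now fix $g$ with $\|b(g)\|_p>2M+3D+1$. Choose a finitely supported $\eta$ with $\|\eta\|_{p'}=1$ and $\langle b(g),\eta\rangle>2M+3D+1$. Let $a=\delta_g/\mu(g)-\delta_e/\mu(e)$, which has mean zero. For all $u,v\in G$,
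$$u^{-1}\big(b(ugv)-b(uv)\big)=b(g)+g\,b(v)-b(v)+O(3D).$$
Averaging over $u=X_{j-1}$ and $v=s_{j+1}\cdots s_k$ gives
$$\E\big[a(s_j)\,X_{j-1}^{-1}b(X_k)\big]=b(g)+O(2M+3D).$$
Replace $b$ by the quasi-cocycle $h\mapsto\sum_y\eta(y)\,b(h)(\,\cdot\,y)$, and $p$ by $\max(p,2)$. Then (iii) holds with $c=1$, and (ii) persists. The series in (i) converges because $G$ is non-amenable, and the moment condition holds by the choice of $\mu_0$.

Suppose now that (B) holds, and let $f\in D_p(G)$ represent a non-zero class. The group $G$ is infinite and $\FC(G)$ is finite, so $G$ is not virtually nilpotent. Let $\mu$ be uniform on a finite symmetric generating set containing $e$, and let $Pf(x)=\sum_s\mu(s)f(xs)$. By Young's inequality, $\|P^k\|_{\ell^p\to\ell^{2p}}\le\|\mu^{*k}\|_\infty^{1/(2p)}$, which is summable. Since $(1-P)f\in\ell^p(G)$, the function
$$\varphi=f-\sum_{k\ge0}P^k(1-P)f$$
satisfies $P\varphi=\varphi$ and $\varphi-f\in\ell^{2p}(G)$.

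If $\varphi$ were constant, we could subtract this constant and assume that $f$ vanishes at infinity. The finitely supported functions $\sgn(f)(|f|-t)_+$ would then tend to $f$ in $D_p(G)$ as $t\to0$, by dominated convergence. So $\varphi$ is not constant. After a left translation we may assume that it is not constant on the support of $\mu$.

The formula $b(g)(x)=\varphi(x^{-1}g)-\varphi(x^{-1})$ defines a cocycle into $\ell^{2p}(G)$ with $m_k=0$ for all $k$. Put $a(s)=b(s)(e)$ on the support of $\mu$, and $a=0$ elsewhere. Then $a$ has mean zero, and
$$b(X_k)(X_{j-1})=b(X_{j-1})(X_{j-1})+a(s_j)+b(s_{j+1}\cdots s_k)(s_j^{-1}).$$
The first term is independent of $s_j$, and the last has mean zero given $s_j$. So the expectation in (iii) equals $\E\,a(s_1)^2>0$. The lemma holds with $2p$ in place of $p$.
\end{proof}

Fix these data for the rest of the section. Let $D$ be the defect of $b$, and put $q=2p$ and $r=1/(2p^2)$. The letter $C$ will denote constants that depend only on the data. For a string $\mathbf{s}=(s_1,\dots,s_k)$ define $T_{\mathbf s}:\ell^p(G)\to\ell^q(G)$ and $Z_{\mathbf s}\in\ell^q(G)$ by
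$$(T_{\mathbf s}\zeta)(x)=\sum_{j=1}^ka(s_j)\,\zeta(xX_{j-1}),\qquad Z_{\mathbf s}=T_{\mathbf s}\,b(X_k).$$
The operator $T_{\mathbf s}$ commutes with the action of $G$. We write $T_k$ and $Z_k$ when $\mathbf s$ is the random string of length $k$. By (iii),
\begin{equation} \label{equ:2}
\E\, Z_k(e)\ge ck.
\end{equation}

\begin{lemma} \label{lemma:moments}
For $k\ge1$ and every fixed $\zeta\in\ell^p(G)$,
$$\E\|T_k\|\le Ck^{1-r},\qquad \E\|T_k\zeta\|_q\le Ck^{\frac12-r}\|\zeta\|_p,\qquad \E\|b(X_k)\|_p\le Ck^{\frac12}.$$
\end{lemma}

\begin{proof}
Let $o=\sum_{j<k}\delta_{X_j}$. Then $\|o\|_1=k$, and $\E\|o\|_2^2\le Ck$ by (i). H\"older's inequality gives $\E\|o\|_t\le Ck^{1/t}$ for $1\le t\le2$. Young's inequality gives $\|T_k\|\le C\|o\|_{q'}$. Since $r\le1/q$, the first estimate follows.

For each $x$ the sum defining $(T_k\zeta)(x)$ is a martingale. By the inequalities of Burkholder and Young,
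$$\E\|T_k\zeta\|_q^q\le C\,\E\sum_x\Big(\sum_yo(y)\zeta(xy)^2\Big)^{p}\le C\|\zeta\|_p^q\;\E\|o\|_{p'}^p .$$
Moreover $\E\|o\|_{p'}^p\le k^{p-1}\E\|o\|_{p'}\le Ck^{p-1/p}$. Taking $q$-th roots gives the second estimate.

Finally, the conditional expectation of $b(X_k)$ given $s_1,\dots,s_j$ is $b(X_j)+X_jm_{k-j}+O(D)$. So $b(X_k)-m_k$ is a sum of martingale differences $d_1,\dots,d_k$ with $\|d_j\|_p\le\|b(s_j)\|_p+C$. Applying Burkholder's inequality at each point of $G$, and then H\"older's, we get
$$\E\|b(X_k)-m_k\|_p^p\le Ck^{p/2-1}\sum_j\E\|d_j\|_p^p\le Ck^{p/2}.\qedhere$$
\end{proof}

\begin{prop} \label{prop:isolated}
Suppose that $G$ satisfies {\rm (A)} or {\rm (B)}. Then $\FC(G)$ is finite. If it is trivial, then $G$ contains an $(F,\epsilon,q)$-isolated element for every finite $F\subset G$ and every $\epsilon>0$.
\end{prop}

\begin{proof}
Split a random string $\mathbf s$ of length $2n$ into halves $\mathbf s'$ and $\mathbf s''$, with products $u$ and $v$. We have
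$$(T_{\mathbf s}\zeta)(x)=(T_{\mathbf s'}\zeta)(x)+(T_{\mathbf s''}\zeta)(xu),\qquad b(uv)=b(u)+u\,b(v)+\Delta,$$
where $\|\Delta\|_p\le D$. Therefore
\begin{align*}
Z_{\mathbf s}(x)={}&Z_{\mathbf s'}(x)+Z_{\mathbf s''}(u^{-1}xu)\\
&+(T_{\mathbf s'}b(v))(u^{-1}x)+(T_{\mathbf s''}b(u))(xu)+(T_{\mathbf s}\Delta)(x).
\end{align*}
The two halves are independent. So by Lemma \ref{lemma:moments} each term on the second line has expected $\ell^q$-norm at most $Cn^{1-r}$.

From now on $k$ and $l\le k$ are powers of $2$. Cut the string of length $k$ into $N=k/l$ blocks of length $l$. Let $Z^{(0)},\dots,Z^{(N-1)}$ be the vectors attached to the blocks, and put $y_i=X_{il}$. Iterating the last formula and summing a geometric series, we get
\begin{equation} \label{equ:3}
Z_k(x)=\sum_{i<N}Z^{(i)}(y_i^{-1}xy_i)+R(x),\qquad \E\|R\|_q\le Ckl^{-r}.
\end{equation}
The case $l=1$ shows that $\E\|Z_k\|_q\le Ck$.

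Let $z\in\FC(G)$. Expanding $b(zg)=b(g\cdot g^{-1}zg)$ in both ways, we see that $\|z\,b(g)-b(g)\|_p$ is bounded in $g$. Since
$$Z_k(z^{-1})-Z_k(e)=T_k\big(z\,b(X_k)-b(X_k)\big)(e),$$
Lemma \ref{lemma:moments} and (\ref{equ:2}) give $\liminf_k\E Z_k(z^{-1})/k\ge c$. As $\|\E Z_k\|_q\le Ck$, this can hold for only finitely many $z$. So $\FC(G)$ is finite.

Assume that $\FC(G)$ is trivial, and write $Z^\circ$ for the restriction of $Z$ to $G\setminus\{e\}$. We claim that
\begin{equation} \label{equ:4}
\E\|Z_k^\circ\|_q/k\to0.
\end{equation}
Fix $l$. For $h\ne e$, the centralizer $G_h$ has infinite index. So the self-adjoint contraction given by $\mu$ on $\ell^2(G/G_h)$ has neither $1$ nor $-1$ as an eigenvalue, and $\mu^{*n}(G_h)\to0$. Hence, as $N\to\infty$,
\begin{equation} \label{equ:5}
\frac1{N^2}\,\E\Big\|\sum_{i<N}\delta_{y_ihy_i^{-1}}\Big\|_2^2=\frac1{N^2}\sum_{i,j<N}\mu^{*l|i-j|}(G_h)\to0.
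\end{equation}
Given $\delta>0$, choose a finite set $H\subset G\setminus\{e\}$ and a bound $L$ with the following property: if we keep only those values of $Z_l^\circ$ which are taken on $H$ and have modulus at most $L$, the error has expected $\ell^q$-norm at most $\delta$. This is possible by dominated convergence. Then (\ref{equ:3}) gives
$$\E\|Z_k^\circ\|_q\le N\delta+L\sum_{h\in H}\E\Big\|\sum_{i<N}\delta_{y_ihy_i^{-1}}\Big\|_2+Ckl^{-r}.$$
Divide by $k$. Letting first $k\to\infty$ and using (\ref{equ:5}), then $\delta\to0$, then $l\to\infty$, we obtain (\ref{equ:4}).

Put $L'=D+\sum_{s\in F}\|b(s)\|_p$. By (\ref{equ:2}), (\ref{equ:4}) and Lemma \ref{lemma:moments}, the variable $\epsilon Z_k(e)-\|Z_k^\circ\|_q-L'\|T_k\|$ has positive expectation for large $k$. Choose a string $\mathbf s$ on which it is positive, and let $w$ be its product. Then $\beta=Z_{\mathbf s}(e)^{-1}\,T_{\mathbf s}\circ b$ has defect at most $\epsilon$ and satisfies (\ref{equ:1}).
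\end{proof}

\section{Cycles and Orientations} \label{S:4}

In this section $2\le q<\infty$, the set $F\subset G$ is finite and symmetric with $e\in F$, and $w$ is $(F,\epsilon,q)$-isolated by means of $\beta$.

We define a directed graph whose \emph{nodes} are the directed $w$-edges of $G$. Formally a node is a pair $v=(x,\pm)$ with $x\in G$, and we write $|v|=x$, $\sgn(v)=\pm1$ and $\bar v=(x,\mp)$. The node $(x,+)$ has tail $t(v)=x$ and head $h(v)=xw$. For $(x,-)$ these are interchanged. There is an \emph{arc} $v\to v'$ if
$$t(v')\in h(v)F\quad\text{and}\quad v'\ne\bar v.$$
Thus directed paths spell reduced words of $G*\mathbb{Z}$. All in-degrees and out-degrees are at most $d=2|F|$, and $v\to v'$ if and only if $\bar v'\to\bar v$. A set of nodes is \emph{acyclic} if it contains no directed cycle.

By (\ref{equ:1}) we have $\beta(xs)-\beta(x)=O(2\epsilon)$ for $s\in F$, and $\beta(xw)-\beta(x)=\delta_x+O(2\epsilon)$. So for every arc $v\to v'$,
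\begin{equation} \label{equ:6}
\beta(h(v'))-\beta(h(v))=\sgn(v')\,\delta_{|v'|}+\zeta_{v,v'},\qquad\|\zeta_{v,v'}\|_q\le4\epsilon.
\end{equation}

\begin{lemma} \label{lemma:girth}
If $4R\epsilon<1$, there is no path $v_0\to\cdots\to v_m$ with $1\le m\le R$ and $|v_m|=|v_0|$.
\end{lemma}

\begin{proof}
Take such a path with $m$ minimal, so that $|v_1|,\dots,|v_m|$ are distinct. If $v_m=v_0$, summing (\ref{equ:6}) along the path gives $1\le4m\epsilon$.

If $v_m=\bar v_0$, then $m\ge2$ and $h(v_0)=t(v_m)\in h(v_{m-1})F$. Hence $\|\beta(h(v_{m-1}))-\beta(h(v_0))\|_q\le2\epsilon$. Summing (\ref{equ:6}) over the first $m-1$ arcs gives $1\le2\epsilon+4(m-1)\epsilon$. Both conclusions contradict $4R\epsilon<1$.
\end{proof}

Put $\alpha=1/(2q)$ and let $\kappa>0$. Let $W$ be a finite set of nodes. A subset $Y\subset W$ with $1\le|Y|\le|W|/2$ is \emph{thin} if it has fewer than $\kappa|Y|^{1-\alpha}$ out-neighbours in $W\setminus Y$, or fewer than $\kappa|Y|^{1-\alpha}$ in-neighbours there.

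\begin{lemma} \label{lemma:thin}
If $\epsilon$ is small enough, depending only on $q$, $|F|$ and $\kappa$, then every finite set $W$ of at least two nodes has a thin subset.
\end{lemma}

\begin{proof}
Suppose that $W$ has none. Fix an integer $R$ with $\kappa R^{1-\alpha}\ge4$, and assume that $4R\epsilon<1$.

There are at most $d|W|$ arcs inside $W$, so the sum of $\|\zeta_{v,v'}\|_q^q$ over these arcs is at most $d|W|(4\epsilon)^q$. The elements $|v|$ with $v\in W$ are at least $|W|/2$ in number. Hence there is $v_0\in W$ such that the numbers $\ell(v,v')=|\zeta_{v,v'}(|v_0|)|$ satisfy
\begin{equation} \label{equ:7}
\sum_{v\to v'\text{ in }W}\ell(v,v')^q\le\epsilon_1^q,\qquad\text{where }\epsilon_1=4(2d)^{1/q}\epsilon.
\end{equation}
We regard $\ell$ as the length of an arc, and put $W'=W\setminus\{\bar v_0\}$. Evaluate (\ref{equ:6}) at $|v_0|$ and sum along a closed path in $W'$ through $v_0$. The left sides cancel, and every arrival at $v_0$ contributes the same sign. So
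\begin{equation} \label{equ:8}
\text{every closed path in $W'$ through $v_0$ has length at least $1$.}
\end{equation}

As $\{v_0\}$ is not thin, there is an arc $v_0\to v_1$ in $W$, and $v_1\in W'$. Let $Y_t$ be the set of nodes reached from $v_1$ by a path in $W'$ of length at most $t$. Suppose that $n=|Y_t|\le|W|/2$. Then $Y_t$ has at least $\kappa n^{1-\alpha}$ out-neighbours in $W\setminus Y_t$.

If $n<R$, each of them is reached from $v_0$ in at most $n+1\le R$ steps, since $v_1$ is joined to every node of $Y_t$ by a path inside $Y_t$. By Lemma \ref{lemma:girth} none of them is $\bar v_0$. All arcs in $W$ have length at most $\epsilon_1$, so $|Y_{t+\epsilon_1}|>n$.

If $n\ge R$, put $t_n=\epsilon_1\big(4/(\kappa n^{1-\alpha})\big)^{1/q}$. By (\ref{equ:7}), at most $\kappa n^{1-\alpha}/4$ arcs are longer than $t_n$. Discarding $\bar v_0$ loses at most $1\le\kappa n^{1-\alpha}/4$ further neighbours. So
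$$|Y_{t+t_n}|\ge n+\tfrac12\kappa n^{1-\alpha}.$$

Start from $t=0$ and repeat these steps until the set has more than $|W|/2$ elements. There are fewer than $R$ steps of the first kind. There are at most $1+2^{1+i\alpha}/\kappa$ steps of the second kind with $2^i\le n<2^{i+1}$. Hence $|Y_{K\epsilon_1}|>|W|/2$, where
$$K=R+(4/\kappa)^{1/q}\sum_{i\ge0}\big(1+2^{1+i\alpha}/\kappa\big)\,2^{-i(1-\alpha)/q}.$$
The series converges because $\alpha<(1-\alpha)/q$, and $K$ depends only on $q$ and $\kappa$.

The same argument with in-neighbours shows that more than $|W|/2$ nodes have a path to $v_0$ in $W'$ of length at most $K\epsilon_1$. These two sets of nodes meet. So there is a closed path in $W'$ through $v_0$ of length at most $(2K+1)\epsilon_1$. For small $\epsilon$ this contradicts (\ref{equ:8}).
\end{proof}

\begin{lemma} \label{lemma:acyclic}
Let $\delta>0$, and let $\epsilon$ be small enough, depending only on $q$, $|F|$ and $\delta$. For every summable weight $m\ge0$ on the nodes there is an acyclic set whose complement carries at most $\delta$ times the total weight.
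\end{lemma}

\begin{proof}
We first show that, given $\delta'>0$ and for $\epsilon$ small enough, every finite set $V$ of nodes becomes acyclic after the deletion of at most $\delta'|V|$ nodes. Put $\kappa=\delta'(1-2^{-\alpha})$, and begin with $V$ as the only part.

If a part $W$ has at least two nodes, choose a thin $Y\subset W$ by Lemma \ref{lemma:thin}. Delete the small set of neighbours that makes $Y$ thin, and split the rest of $W$ into $Y$ and its complement. No remaining cycle meets both new parts. Pay for the deleted nodes by charging $\kappa|Y|^{-\alpha}$ to each node of $Y$.

The successive sets $Y$ in which a given node is charged decrease in size by a factor of at least $2$. So each node is charged at most $\kappa\sum_{i\ge0}2^{-\alpha i}=\delta'$ in total. In the end all parts have at most one node, and there are no loops by Lemma \ref{lemma:girth}. This proves the assertion.

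Now choose integers $M,L\ge2$ with $2d/M\le\delta/3$ and $1/L\le\delta/3$, and let $\delta'=\delta/(3M^L)$. We delete nodes in three rounds, each costing at most $\delta/3$ of the total weight.

First delete the nodes of weight zero, and every $v$ which has an in-neighbour or out-neighbour of weight greater than $Mm(v)$. The levels $\lfloor\log_Mm(v)\rfloor$ of adjacent surviving nodes now differ by at most $1$.

Next delete the lightest of the $L$ classes of nodes defined by the level modulo $L$. The surviving nodes fall into bands of $L-1$ consecutive levels, with no arcs between different bands. Each band is finite, and within it the weights differ by a factor of at most $M^L$.

Finally, make each band acyclic by deleting a fraction at most $\delta'$ of its nodes.
\end{proof}

An \emph{orientation} selects exactly one node from each pair $\{v,\bar v\}$. A point $y\in G$ is \emph{bad} for it if there are distinct selected nodes $v,v'$ with $h(v)=y$ and $h(v')\in yF$.

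\begin{prop} \label{prop:orient}
Let $\delta>0$, and let $\epsilon$ be small enough, depending only on $q$, $|F|$ and $\delta$. For every probability measure $\nu$ on $G$ there is an orientation whose bad points have $\nu$-measure at most $\delta$.
\end{prop}

\begin{proof}
Put $m(v)=\nu(h(v)F)+\nu(t(v)F)$. Then $m(\bar v)=m(v)$, and the total weight is $4|F|$. By Lemma \ref{lemma:acyclic} there is an acyclic set whose complement has weight at most $\delta/2$. Intersect it with its image under $v\mapsto\bar v$. We get an acyclic set $V$, closed under reversal, whose complement has weight at most $\delta$.

Choose a total order on $V$ in which all arcs increase. As in the usual solution of $2$-satisfiability, select $v\in V$ when $v>\bar v$. Orient the remaining pairs arbitrarily.

Let $y$ be bad because of $v$ and $v'$. Then $v\to\bar v'$ and $v'\to\bar v$ are arcs. If both $v$ and $v'$ were in $V$, we would have $v<\bar v'<v'<\bar v<v$. So one of them lies outside $V$. Since $y\in h(v)F\cap h(v')F$, the measure of the bad set is at most the weight of the complement of $V$.
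\end{proof}

\section{Selflessness and ${\bf K_0}^+$} \label{S:5}

We begin by stating the results of Robert and Ozawa that we need. Tensor products of $C^*$-algebras are minimal, $\odot$ is the algebraic tensor product, and $\tau_G$ is the canonical trace of $C^*_r(G)$.

\begin{thm}[{\cite[Theorems 2.6 and 3.1]{R25}}] \label{thm:robert}
Let $G$ be an infinite group. Suppose that the diagonal embedding of $C^*_r(G)$ into a norm ultrapower $C^*_r(G)^{\mathcal U}$ extends to a trace preserving embedding of $C^*_r(G*\mathbb{Z})$. Then $(C^*_r(G),\tau_G)$ is selfless. In that case $C^*_r(G)$ is simple, has $\tau_G$ as its only tracial state, has stable rank one, and has strict comparison with respect to $\tau_G$.
\end{thm}

For a countable tree $T$, let $\overline T$ be the union of its vertices and ends, with the compact topology generated by the half-trees. A point of $\overline T$ determines the orientation of $T$ in which all edges are directed away from it. This identifies $\overline T$ with the space of orientations in which no vertex has two incoming edges, in the topology of pointwise convergence. We need the following theorem only for trivial actions on the coefficient algebra.

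\begin{thm}[{\cite[\S 2]{O25}}] \label{thm:ozawa}
Let a countable group $\Gamma$ act on a countable tree $T$. Consider a unitary representation of $\Gamma$ and a commuting representation of a $C^*$-algebra $B$ on a Hilbert space. Suppose that there is a $\Gamma$-equivariant unital representation of $C(\overline T)$ on this space which commutes with $B$. If for every vertex stabilizer $\Lambda$ the representation of $\mathbb{C}[\Lambda]\odot B$ is continuous in the norm of $C^*_r(\Lambda)\otimes B$, then the representation of $\mathbb{C}[\Gamma]\odot B$ is continuous in the norm of $C^*_r(\Gamma)\otimes B$.
\end{thm}

Our main result is the following.

\begin{thm} \label{thm:main}
Let $G$ be a countable group which satisfies {\rm (A)} or {\rm (B)} and has no non-trivial finite normal subgroup. Let $\Gamma=G*\langle z\rangle$, where $z$ has infinite order. Then there are homomorphisms $\pi_n:\Gamma\to G$, equal to the identity on $G$, such that:
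\begin{enumerate}
\item for every $\gamma\in\Gamma\setminus\{e\}$ we have $\pi_n(\gamma)\ne e$ for all large $n$;
\item for every $C^*$-algebra $B$ and every $x\in\mathbb{C}[\Gamma]\odot B$,
$$\lim_{n\to\infty}\|(\pi_n\odot\mathrm{id})(x)\|_{C^*_r(G)\otimes B}=\|x\|_{C^*_r(\Gamma)\otimes B}.$$
\end{enumerate}
In particular $(C^*_r(G),\tau_G)$ is selfless.
\end{thm}

\begin{proof}
By Proposition \ref{prop:isolated}, $\FC(G)$ is a finite normal subgroup, so it is trivial. Let $F_n$ be finite symmetric sets which contain $e$ and increase to $G$. By Propositions \ref{prop:isolated} and \ref{prop:orient} there are $w_n\in G$ with the following property: for every probability measure $\nu$ on $G$, some orientation of the $w_n$-edges has a bad set, relative to $F_n$, of measure at most $1/n$. Put $\pi_n(z)=w_n$.

We first prove that $\limsup_n\|x_n\|\le\|x\|$, where $x_n=(\pi_n\odot\mathrm{id})(x)$. We may assume that $B$ is a unital subalgebra of $\mathcal L(\mathcal K)$. Realize $C^*_r(G)\otimes B$ on $\ell^2(G,\mathcal K)$ by the right regular representation $(\rho(g)\xi)(y)=\xi(yg)$. Choose unit vectors $\xi_n$ and a free ultrafilter $\mathcal U$ with $\lim_{\mathcal U}\|x_n\xi_n\|=\limsup_n\|x_n\|$. Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ and put
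$$\nu_n=\sum_{i\ge1}2^{-i}\sum_{y\in G}\|\xi_n(y)\|^2\,\delta_{y\pi_n(\gamma_i)}.$$
Choose an orientation whose bad set has $\nu_n$-measure at most $1/n$. Let $\theta_n(y)$ be the sign for which the node $(y,\theta_n(y))$ is selected.

Let $T$ be the Bass--Serre tree with vertex set $\Gamma/G$ and one edge from $\gamma G$ to $\gamma zG$ for each $\gamma\in\Gamma$. Its orientations form the compact $\Gamma$-space $\Omega=\{+,-\}^\Gamma$, which contains $\overline T$ as a closed invariant subset. For $y\in G$ define $\omega_{n,y}\in\Omega$ by
$$\omega_{n,y}(\gamma)=\theta_n(y\pi_n(\gamma)).$$
Then $\omega_{n,y\pi_n(\gamma)}=\gamma^{-1}\omega_{n,y}$. So the representation $M_n$ of $C(\Omega)$ given by $(M_n(f)\xi)(y)=f(\omega_{n,y})\xi(y)$ is covariant for $\rho\circ\pi_n$ and commutes with $B$. On the ultraproduct Hilbert space we obtain a covariant pair $(M,\sigma)$ for $(C(\Omega),\Gamma)$, a commuting representation of $B$, and the unit vector $\xi=(\xi_n)$.

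We claim that $M(f)\xi=0$ whenever $f$ vanishes on $\overline T$. Write the directed edges of $T$ as $(\gamma,+)$, with head $\gamma z$, and $(\gamma,-)$, with head $\gamma$. Here the heads are taken in $\Gamma$, and each edge points into the coset of its head. The set $\Omega\setminus\overline T$ is covered by clopen sets $U$, each of which says that two given distinct directed edges into one vertex are both selected. The heads of these edges have the form $\gamma_i$ and $\gamma_is$ with $s\in G$.

If $\omega_{n,y}\in U$, the two edges give selected nodes with heads $y\pi_n(\gamma_i)$ and $y\pi_n(\gamma_i)s$. These nodes are distinct: either $s\ne e$ and their heads differ, or $s=e$ and their signs differ. So $y\pi_n(\gamma_i)$ is bad as soon as $s\in F_n$. It follows that $\|M_n(1_U)\xi_n\|^2\le2^i/n$ for large $n$. Hence $M(1_U)\xi=0$, and the claim follows.

The functions vanishing on $\overline T$ form a $\Gamma$-invariant ideal. Therefore $M$ factors through $C(\overline T)$ on the closed subspace generated by $\xi$ under $M$, $\sigma$ and $B$. Since $\pi_n$ is the identity on $G$, the representation of $\mathbb{C}[G]\odot B$ on this subspace is continuous in the norm of $C^*_r(G)\otimes B$. All vertex stabilizers are conjugate to $G$. Theorem \ref{thm:ozawa} now gives $\lim_{\mathcal U}\|x_n\xi_n\|\le\|x\|$, as required.

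Take $B=\mathbb{C}$. For every free ultrafilter $\mathcal U$, the maps $\pi_n$ induce a unital $*$-homomorphism $C^*_r(\Gamma)\to C^*_r(G)^{\mathcal U}$ which extends the diagonal embedding. The algebra $C^*_r(\Gamma)$ is simple and has a unique trace \cite{PS79}. So this homomorphism is injective and trace preserving. As $\mathcal U$ is arbitrary, (1) follows, and Theorem \ref{thm:robert} gives selflessness.

Finally, by (1), $\pi_n$ is eventually injective on any given finite subset of $\Gamma$. Transporting finitely supported vectors by $\pi_n$ shows that $\liminf_n\|x_n\|\ge\|x\|$. This completes the proof of (2).
\end{proof}

\begin{cor} \label{cor:betti}
Let $G$ be a countable group with $\beta_1^{(2)}(G)>0$, or more generally one satisfying {\rm (A)} or {\rm (B)}. The following are equivalent:
\begin{enumerate}
\item $G$ has no non-trivial finite normal subgroup;
\item $C^*_r(G)$ is simple;
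\item $C^*_r(G)$ has a unique trace;
\item $(C^*_r(G),\tau_G)$ is selfless.
\end{enumerate}
When they hold, $C^*_r(G)$ has stable rank one and strict comparison, and
$${\bf K_0}(C^*_r(G))^+=\{\gamma\in{\bf K_0}(C^*_r(G))\ |\ {\bf K_0}(\tau_G)(\gamma)>0\}\cup\{0\}.$$
\end{cor}

\begin{proof}
A non-trivial finite normal subgroup gives a non-trivial central projection, which rules out (2) and (3). Theorem \ref{thm:main} shows that (1) implies (4). Theorem \ref{thm:robert} shows that (4) implies (2), (3), stable rank one and strict comparison.

Let $P$ and $Q$ be projections in a matrix algebra over $C^*_r(G)$. If $Q$ has smaller trace than $P$, strict comparison makes $Q$ equivalent to a subprojection of $P$, so $[P]-[Q]$ is positive. The other inclusion holds because $\tau_G$ is faithful.
\end{proof}

For amalgams this gives a criterion which, unlike the description of ${\bf K_0}^+$ in \cite{I11}, involves neither conjugates of the amalgamated subgroup nor its ${\bf K_1}$ group.

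\begin{cor}
Let $G=G_1*_HG_2$ be countable with no non-trivial finite normal subgroup, and suppose that $\beta_1^{(2)}(H)<\beta_1^{(2)}(G_1)+\beta_1^{(2)}(G_2)$. Then all conclusions of Corollary \ref{cor:betti} hold for $G$.
\end{cor}

\begin{proof}
The Mayer--Vietoris sequence in $\ell^2$-homology and the additivity of dimension \cite[Chapter 6]{L02} give
$$\beta_1^{(2)}(G)\ge\beta_1^{(2)}(G_1)+\beta_1^{(2)}(G_2)-\beta_1^{(2)}(H)>0.\qedhere$$
\end{proof}

\begin{remark}
Conclusion {\rm (1)} of Theorem \ref{thm:main} says that $G$ satisfies no mixed identity. It fails for the $C^*$-simple group $\mathbb{F}_2\times\mathbb{F}_2$, whose reduced $C^*$-algebra is nevertheless selfless \cite{O25}. So a positive solution of \cite[Problem XCI]{STW25} in general could not use retractions alone.
\end{remark}

\section{$\ell^p$-Cohomology of Amenable Groups} \label{S:6}

Nothing in the treatment of case (B) assumed that $G$ is non-amenable. Theorem \ref{thm:main} therefore yields a vanishing theorem.

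\begin{thm} \label{thm:gromov}
Let $G$ be a finitely generated group which is amenable or satisfies a non-trivial law. Then $\overline{H}^1_p(G)=0$ for every $1<p<\infty$.
\end{thm}

\begin{proof}
Suppose that $G$ satisfies (B). By Lemma \ref{lemma:fc}, the quotient $Q=G/\FC(G)$ satisfies (B) and has no non-trivial finite normal subgroup. In particular $Q$ is infinite, and Theorem \ref{thm:main} applies to it.

Then $C^*_r(Q)$ is simple, so $Q$ is not amenable. Moreover $Q*\mathbb{Z}$ contains free groups of every finite rank, and by conclusion (1) each non-trivial element of these has a non-trivial image in $Q$ under some $\pi_n$. So $Q$ satisfies no non-trivial law. Both properties pass from $Q$ to $G$, contrary to the hypothesis.
\end{proof}

The case $p=2$ shows in particular that the first $\ell^2$-Betti number of a finitely generated group of finite exponent is zero. For prime exponents this was proved by Feldkamp and Kionke \cite{FK23}. Our argument gives no information about Gromov's conjecture in higher degrees.

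\end{document}
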